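\documentclass[reqno]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bH}{\mathbb H}
\newcommand{\cH}{\overline{\mathbb H}}
\newcommand{\bT}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fn}{\mathfrak n}
\newcommand{\dd}{\mathsf d}
\newcommand{\mm}{\mathsf m}
\newcommand{\iu}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
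\newcommand{\hG}{\widehat G}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[GOE and Poisson statistics on random regular graphs]{The Transition from GOE to Poisson Statistics for the Anderson Model on Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the local eigenvalue statistics of the Anderson model with Gaussian disorder on a random $d$-regular graph, for every fixed $d\ge3$, every disorder strength, and every energy. The delocalized energies form a finite union of bounded open intervals, given by the criterion of Abou-Chacra, Anderson, and Thouless. At these energies the eigenvalues have GOE statistics and each eigenvector spreads over the whole graph. At all other energies, including the mobility edges themselves, the statistics are Poisson and each eigenvector is essentially carried by boundedly many vertices.
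\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Anderson \cite{And58} predicted that strong disorder prevents waves from spreading. In a finite sample, the resulting transition should be visible in the spacings of the eigenvalues. At delocalized energies the eigenvalues should repel like those of the Gaussian Orthogonal Ensemble (GOE). At localized energies they should form a Poisson process. The two regimes should meet at isolated energies, the \emph{mobility edges}.

On the infinite regular tree, or Bethe lattice, Abou-Chacra, Anderson, and Thouless \cite{AAT73} derived a recursion for the resolvent and proposed a criterion for the transition. Localization at strong disorder was proved in \cite{AM93}, and delocalization at weak disorder in \cite{Kle98,DS25}. Aizenman and Warzel \cite{AW13} found nearly complementary criteria for the two phases, which Bapst \cite{Bap14} evaluated at large degree. Aggarwal and Lopatto \cite{AL25} then proved that mobility edges exist when the degree is sufficiently large.

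The finite counterpart of the Bethe lattice is the random regular graph, where a transition from GOE to Poisson statistics has long been conjectured \cite{AW06,Gei15}. Its nature has been debated in the physics literature. An intermediate phase of extended but non-ergodic states was proposed in \cite{DAKS14} and disputed in \cite{TMS16}, and the critical point was predicted to behave like the localized phase \cite{TM19}.

Rigorous results cover parts of this picture. Geisinger \cite{Gei15} proved Poisson statistics along subsequences, for bounded disorder, when fractional moments of the resolvent decay at $43$ times the rate needed for localization. Quantum ergodicity at weak disorder was proved in \cite{AS17}. Bulk universality without disorder was recently established in \cite{OAI26a,HHW26}, and \cite{OAI26b} extends it to sufficiently weak uniform disorder at energies inside the unperturbed band. The work closest to ours is that of Liu and Lopatto \cite{LL26}, who transferred the mobility edge of \cite{AL25} to random regular graphs with Gaussian disorder. Their theorem requires a large degree, and it concerns averages of eigenvectors over energy windows that contain order $N$ eigenvalues.

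Here we prove the conjectured dichotomy for Gaussian disorder, with no restriction on the degree, the disorder strength, or the energy. Our conclusions concern individual eigenvalues and eigenvectors.

\subsection{Main Result}
Fix $d\ge3$ and $t>0$, and set $K=d-1$. Let $A_N$ be the adjacency matrix of a uniformly random simple $d$-regular graph on $[N]$, where $Nd$ is even. Let $V_N$ be an independent diagonal matrix of i.i.d.\ centered Gaussians with variance $t^{-2}$ and density $\rho$. We study
\[
H_N=-A_N+V_N,
\]
so that $tH_N$ is the matrix considered in \cite{LL26}. Let $(\lambda_j,u_j)$ be its orthonormal eigenpairs. Let $R(z)$ be the resolvent of the same model on the $d$-regular tree $\bT$ with root $o$.

We will show that for every $E\in\R$ there is exactly one law $\sigma_E$ on $\R$ satisfying
\[
X\overset{d}{=}(V-E-X_1-\dots-X_K)^{-1},
\]
where $V\sim\rho$ and $X,X_1,X_2,\dots\sim\sigma_E$ are independent. Put $U=V-E-X_2-\dots-X_K$ and
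\begin{equation}\label{e:P}
(\cP f)(\gamma)=\E\Big[\frac1{|U-\gamma|}\,f\Big(\frac1{U-\gamma}\Big)\Big].
\end{equation}
Let $\Lambda(E)$ be the spectral radius of $\cP$ on $L^2(\R)$, and define
\[
\cD=\{E\in\R:K\Lambda(E)>1\},\qquad \fn(E)=\E\big[\rho(E+X_1+\dots+X_d)\big].
\]
Given $E$, we write $e_j=N(\lambda_j-E)$ and $\Xi_N=\sum_j\delta_{e_j}$. Point processes converge in distribution for the vague topology. Recall that $\mathrm{Sine}_1$ is the bulk limit of the GOE.

\begin{theorem}\label{t:main}
For every $d\ge3$ and $t>0$, the following hold.
\begin{enumerate}
\item The functions $\Lambda$ and $\fn$ are positive and real-analytic, and $\fn$ is the density of states on $\bT$. The set $\cD$ is a finite, possibly empty, union of bounded open intervals. As $z\to E$ in the upper half-plane, $\Im R_{oo}(z)$ converges in probability to a limit $Y_E$, which is almost surely positive if $E\in\cD$ and zero otherwise.
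\item If $E\in\cD$, then $\Xi_N$ converges to the $\mathrm{Sine}_1$ process of intensity $\fn(E)$. Moreover, let $Z$ be a standard Gaussian independent of $Y_E$, and let $W_2$ be the quadratic Wasserstein distance. Then for every $L>0$, in probability,
\[
\max_{j:|e_j|\le L}W_2\bigg(\frac1N\sum_{x=1}^N\delta_{\sqrt N u_j(x)},\ \mathrm{Law}\Big(Z\sqrt{\tfrac{Y_E}{\pi\fn(E)}}\Big)\bigg)\longrightarrow0 .
\]
\item If $E\notin\cD$, then $\Xi_N$ converges to the Poisson process of intensity $\fn(E)$. Moreover, for every $L>0$,
\begin{equation}\label{e:loc}
\lim_{\delta\to0}\limsup_{N\to\infty}\E\sum_{j:|e_j|\le L}\ \sum_{x=1}^N u_j(x)^2\,\one\{u_j(x)^2\le\delta\}=0 .
\end{equation}
\end{enumerate}
\end{theorem}

By part (2), no eigenvector near a delocalized energy puts a positive fraction of its mass on $o(N)$ vertices. By part (3), an eigenvector near any other energy has almost all of its mass on at most $1/\delta$ vertices. So there is no intermediate phase, and the mobility edges belong to the localized one.

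The theorem contains the result of \cite{LL26}. For an interval $I$, that paper considers
\[
Q_I=N\,\#\{j:\lambda_j\in I\}^{-2}\sum_x\Big(\sum_{\lambda_j\in I}u_j(x)^2\Big)^2,
\]
and distinguishes the phases by whether $Q_I$ stays bounded as $I$ shrinks.

\begin{corollary}\label{c:LL}
For every $d\ge3$, $t>0$, and $E\in\R$, the quantity $Q_{[E-\eps,E+\eps]}$ converges in probability to a constant as $N\to\infty$. As $\eps\to0$, this constant stays bounded if $E\in\cD$ and tends to infinity otherwise. In the large-degree regime of \cite{LL26}, with mobility edges $\pm\mathfrak M$, we have $t\cD=(-\mathfrak M,\mathfrak M)$.
\end{corollary}

We treat only Gaussian disorder, so the result of \cite{OAI26b} for uniform disorder is not a special case of ours. We do not determine the number of intervals in $\cD$ outside the large-degree regime. We also prove neither $\ell^\infty$ bounds nor exponential decay for the eigenvectors.

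\subsection{Proof Ideas}
We first classify the solutions of the recursion at a real energy. The recursion contracts hyperbolic distances \cite{FHS07}. We weight this contraction by a transmission coefficient, similar to the measures used in \cite{AS17}, and find that equality is forced. This leaves at most one non-real solution. The Cauchy projection, which we learned from \cite{DS25}, allows the same argument to show that the real solution is unique and stable. The operator $\cP$, of the type introduced in \cite{KS80}, then decides whether the non-real solution exists. One direction of this criterion is a version, valid at every energy, of the resonant delocalization of \cite{AW13,AL25}.

On the finite graph, we cut some edges and attach absorbing potentials to the free ends. The ends are exchangeable, as in local resampling \cite{BHY19}, and their resolvent is a contraction. Their empirical law therefore nearly solves the recursion, however close the spectral parameter is to the real axis. A local law for such an empirical law at weak disorder appears in \cite{OAI26b}.

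For $E\notin\cD$, we follow the amplitude transmitted between two ends. Its weighted mean obeys a balance inequality, in which cancellation between branches is paid for by a source of size $1/N$. Choosing the weight appropriately shows that typical off-diagonal resolvent entries are $o(1/N)$, even at a mobility edge. Minami's determinant \cite{Min96} then gives all factorial moments of $\Xi_N$.

For $E\in\cD$, we show that eigenvectors are Gaussian waves by the entropy method of Backhausz and Szegedy \cite{BS19}; see also \cite{DM26}. Three ingredients of our version appear at weak disorder in \cite{OAI26b}: conditioning on the potential, splitting the precision of a star among its edges, and removing the mean by a small change of all potentials. Noise with covariance $\Im G$ is also used in \cite{HHW26}. The works \cite{OAI26b,HHW26} conclude with Dyson Brownian motion and loop equations, respectively. We instead combine rotations of the Gaussian coordinates, as in \cite{HHW26}, with resampling of the potential, and show that a scattering matrix is exactly circular orthogonal (compare \cite{Bro95}). The eigenvalues are then read off from this matrix, in the spirit of \cite{BO01}.

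\section{Proof Outline}

\subsection{Notations and Conventions}
Constants $C,c>0$ may depend on $d$, $t$, and $E$, and may change between occurrences. Let $\bH$ be the upper half-plane. We give $\cH=\bH\cup\R\cup\{\infty\}$ the chordal metric, and write $\dd$ for the associated Wasserstein-$1$ distance. The function $\cW(\gamma)=\Im\gamma/(1+|\gamma|^2)$ is comparable to the distance to the boundary.

For $\Im z\ge0$ and a law $\mu$ on $\cH$, let $T_z\mu$ be the law of $(V-z-\sum_{j=1}^K\Gamma_j)^{-1}$, where the $\Gamma_j\sim\mu$ and $V$ are independent. This variable is zero if some $\Gamma_j=\infty$. A \emph{solution at $z$} is a fixed point of $T_z$. For $z\in\bH$ there is a unique solution $\mu_z$, and it attracts all iterates \cite[Section 3]{DS25}. It is the law of $\Gamma_{y\to x}(z)$, the diagonal resolvent entry at $y$ when the edge $xy$ is removed from $\bT$. We have $R_{oo}=(V_o-z-\sum_{y\sim o}\Gamma_{y\to o})^{-1}$.

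Since $\rho$ is bounded,
\begin{equation}\label{e:tail}
T_z\mu(|\gamma|>u)\le C/u .
\end{equation}
If $\mu'$ satisfies this tail bound, then
\begin{equation}\label{e:holder}
\dd(T_z\mu,T_{z'}\mu')\le C\big(\dd(\mu,\mu')+|z-z'|\big)^c .
\end{equation}
Indeed, let $\delta=\dd(\mu,\mu')$. Outside an event of probability $C\delta^{1/4}$, optimally coupled inputs have modulus at most $C\delta^{-1/4}$ and Euclidean distance at most $C\delta^{1/4}$. When $\mu,\mu',z,z'$ are all real, the same argument bounds the $L^1$ distance of the densities. By \eqref{e:tail} and \eqref{e:holder}, limit points of approximate solutions are solutions.

Let $\mathcal A$ be the space of continuous functions on $\cH$ that are holomorphic in $\bH$. The \emph{Cauchy projection} $\mu^\flat$ is the law of $\Re\Gamma+\mathsf C\Im\Gamma$, where $\Gamma\sim\mu$ and $\mathsf C$ is an independent standard Cauchy variable. It is the unique law on the boundary that agrees with $\mu$ on $\mathcal A$. Hence $(T_{E+\iu\eta}\mu)^\flat=T^\eta_E\mu^\flat$, where $T_E^\eta$ is $T_E$ with $V$ replaced by $V+\eta\mathsf C$. The map $\mu\mapsto\mu^\flat$ is H\"older continuous for $\dd$.

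Set $G(z)=(H_N-z)^{-1}$. For $S\subset[N]$, define the \emph{self-energy} $\Sigma_S$ by $G_{SS}=(V_S-z-\Sigma_S)^{-1}$, and put $\Sigma_x=\Sigma_{\{x\}}$. The matrix $\Sigma_S$ is independent of $V_S$, and $\Im\Sigma_S\ge0$. We use the Ward identity $\Im G=\Im z\,G^*G$ and the following standard facts.

\begin{lemma}\label{l:standard}
Let $\tilde\rho$ be the Poisson extension of $\rho$.
\begin{enumerate}
\item (Wegner.) For $\zeta\in\bH$, we have $\E\Im(V-\zeta)^{-1}=\pi\tilde\rho(\zeta)\le C$.
\item \cite{AM93} On any finite graph, $\P(|G_{xy}(z)|>u)\le C/u$.
\item \cite{Min96,BHS07,GV07} If $|S|=k$, the expectation of $\det\Im G_{SS}(z)$ over $V_S$ is at most $(\pi\|\rho\|_\infty)^k$.
\end{enumerate}
\end{lemma}

The configuration model is simple with probability bounded below \cite{Wor99}. We may therefore prove tightness and convergence in probability in that model.

\subsection{Mobility Edges on the Bethe Lattice}
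The following theorem is proved in Section~\ref{s:tree}.

\begin{theorem}\label{t:tree}
At each $E\in\R$ there is a unique real solution $\sigma_E$. The functions $\Lambda$ and $\fn$ are positive and real-analytic, and $\Lambda(E)\to0$ as $|E|\to\infty$.
\begin{enumerate}
\item If $E\in\cD$, there is exactly one other solution $\mu_E$ at $E$. As $z\to E$, the variable $\Gamma_{y\to o}(z)$ converges in probability to an $\bH$-valued limit with law $\mu_E$. All moments of $|\Gamma_{y\to o}(z)|$ and $1/\Im\Gamma_{y\to o}(z)$ stay bounded.
\item If $E\notin\cD$, then $\dd(\mu,\sigma_E)\le C(\dd(\mu,T_z\mu)+|z-E|)^c$ for all $\mu$ and $z$.
\end{enumerate}
\end{theorem}

\subsection{Resolvent Criteria for GOE and Poisson Statistics}
The next two propositions are proved in Sections~\ref{s:open} and \ref{s:loc}.

\begin{proposition}\label{p:deloc}
Let $E\in\cD$, and let $\eta,\eta'\to0$ with $N\eta,N\eta'\to\infty$. Then $G_{11}(E+\iu\eta)-G_{11}(E+\iu\eta')\to0$ in probability.
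\end{proposition}

\begin{proposition}\label{p:loc}
Let $E\notin\cD$. Fix $w\in\bH$ and $S=\{1,\dots,k\}$, and set $z=E+w/N$. Then $N\Im\Sigma_1(z)$ is tight and, in probability,
\[
N\big\|\Sigma_S(z)-\diag(\Sigma_x(z))_{x\in S}\big\|\to0,\qquad \frac1N\sum_{x=1}^N\delta_{\Sigma_x(z)}\to\sigma_E^{*d}.
\]
\end{proposition}

The following lemma is proved in Section~\ref{s:criteria}, using the Gaussian wave theorem of Section~\ref{s:waves}.

\begin{lemma}\label{l:criteria}
The conclusion of Proposition~\ref{p:deloc} implies that of Theorem~\ref{t:main}(2), and the conclusion of Proposition~\ref{p:loc} implies that of Theorem~\ref{t:main}(3).
\end{lemma}

\subsection{Proof of Main Result}
\begin{proof}[Proof of Theorem~\ref{t:main}]
The analytic function $K\Lambda-1$ tends to $-1$ at infinity, so it has finitely many zeros. The convergence of $\Im R_{oo}$ follows from Theorem~\ref{t:tree}. Since $\mu_z^\flat\to\sigma_E$, Lemma~\ref{l:standard}(1) gives
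\begin{equation}\label{e:dos}
\E\Im R_{oo}(z)=\pi\,\E\,\tilde\rho\Big(z+\sum_{y\sim o}\Gamma_{y\to o}(z)\Big)\longrightarrow\pi\fn(E)\qquad\text{as }z\to E .
\end{equation}
Thus $\fn$ is the density of states, and $\E Y_E=\pi\fn(E)$ for $E\in\cD$. Parts (2) and (3) follow from the two propositions and Lemma~\ref{l:criteria}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:LL}]
Let $I=[E-\eps,E+\eps]$, and let $m$ be the mass of $I$ under the spectral measure at $o$. Local convergence gives $Q_I\to\E m^2/(\E m)^2$. We have $m\le2\eps\Im R_{oo}(E+\iu\eps)$ and $\E m\sim2\eps\fn(E)$. If $E\in\cD$, the moment bounds apply. Otherwise $m/\E m$ has mean one and tends to zero in probability, so its second moment diverges. The last claim follows from the main theorem of \cite{LL26}, because $\cD$ is open.
\end{proof}

\section{The Recursion on the Bethe Lattice}\label{s:tree}

\subsection{Non-real Solutions}
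A solution at a real energy satisfies $\mu(\R)=\mu(\R)^K$. It is therefore either real or carried by $\bH$.

\begin{lemma}\label{l:moments}
For each $m\ge1$ there is $\eps>0$, locally uniform in $z$, with the following property. If the law of $\Gamma$ is a solution at $z$ and $\P(\Im\Gamma<1/u)\le\eps$, then $\E[|\Gamma|^m+(\Im\Gamma)^{-m}]\le C_mu^m$.
\end{lemma}

\begin{proof}
Write $\Gamma=(V-z-\sum_j\Gamma_j)^{-1}$. Put $Y=\Im\Gamma$ and $S=\Im(-1/\Gamma)=\Im z+\sum_jY_j$, and define $Y_j,S_j$ likewise for $\Gamma_j$. Since $S_j=Y_j/|\Gamma_j|^2$, Cauchy--Schwarz gives $|\sum_j\Gamma_j|^2\le S\sum_jS_j^{-1}$. Hence
\[
Y^{-1}\le2|V-z|^2S^{-1}+2\sum\nolimits_jS_j^{-1}.
\]
Each $S_j$ has the law of $S$, the variable $V$ is independent of $S$, and $S\ge\max(Y_1,Y_2)$. So for every $M$,
\[
\E(Y^{-1}\wedge M)^m\le C_m\E(S^{-1}\wedge M)^m\le C_m\big(u^m+\eps\,\E(Y^{-1}\wedge M)^m\big).
\]
Take $\eps=1/(2C_m)$, let $M\to\infty$, and use $|\Gamma|\le S^{-1}$.
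\end{proof}

\begin{lemma}\label{l:rigid}
Let $E\in\R$ and $|\zeta|\ge1$. Let $(\Gamma,\Gamma',D)\in\bH^2\times\C$ be random, with $\E|D|<\infty$. Suppose that it has the same law as
\[
\hat\Gamma=\Big(V-E-\sum_{j=1}^K\Gamma_j\Big)^{-1},\qquad\hat\Gamma'=\Big(V-E-\sum_{j=1}^K\Gamma'_j\Big)^{-1},\qquad\hat D=\zeta^{-1}\hat\Gamma\hat\Gamma'\sum_{j=1}^KD_j,
\]
where $(\Gamma_j,\Gamma_j',D_j)$ are independent copies. Then $D=0$ almost surely.
\end{lemma}

\begin{proof}
Take one further copy, with index $0$. Put $y_j=(\Im\Gamma_j\Im\Gamma_j')^{1/2}$ and $\hat y=(\Im\hat\Gamma\Im\hat\Gamma')^{1/2}$, and define
\[
a=\frac1{|1-\hat\Gamma\Gamma_0||1-\hat\Gamma'\Gamma_0'|},\qquad r=a|\hat\Gamma\hat\Gamma'|=\Big|V-E-\sum_{j=0}^K\Gamma_j\Big|^{-1}\Big|V-E-\sum_{j=0}^K\Gamma'_j\Big|^{-1}.
\]
The variable $r$ is symmetric in the indices $0,\dots,K$. With sums over $1\le j\le K$, the triangle inequality, this symmetry, and Cauchy--Schwarz give
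\[
\E\big[a|\hat D|y_0\big]\le\E\Big[ry_0\Big|\sum D_j\Big|\Big]\le\E\Big[ry_0\sum|D_j|\Big]=\E\Big[r|D_0|\sum y_j\Big]\le\E\big[a|D_0|\hat y\big].
\]
The two ends are equal, because the hatted triple and the triple with index $0$ are i.i.d. All terms are finite, by $ry_0\le1/y_0$ and Lemma~\ref{l:moments}. Hence the triangle inequality is an equality, and $D_1\overline{D_2}\ge0$ almost surely. By independence, the nonzero values of $D$ lie on one fixed ray. If $\P(D\ne0)>0$, then $\arg(\hat\Gamma\hat\Gamma')=\arg\zeta$ with positive probability. This is impossible, since $\arg\hat\Gamma+\arg\hat\Gamma'\in(0,2\pi)$ is a strictly monotone function of $V$.
\end{proof}

Take $\zeta=1$ and $D=\Gamma-\Gamma'$. We find that
\begin{equation}\label{e:diag}
\text{a coupling of non-real solutions that is invariant under the recursion satisfies }\Gamma=\Gamma'.
\end{equation}
The couplings of two given solutions form a compact convex set preserved by the recursion. By the Schauder--Tychonoff theorem, an invariant coupling exists. So there is at most one non-real solution.

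\subsection{The Real Solution}
Any limit point of $\mu_{E+\iu\eta}^\flat$ as $\eta\to0$ is a real solution. Let $\sigma$ be an arbitrary real solution. Let $\rho_E$ be the law of $E-V$, and let a tilde denote the image of a measure under $x\mapsto-1/x$. Then $\tilde\sigma=\rho_E*\sigma^{*K}$ has a bounded, positive, continuous density, so $\sigma(x)\asymp x^{-2}$ for $|x|\ge1$. It follows that $\tilde\sigma$ and the density $p_E$ of $U$ are both comparable to $(1+x^2)^{-1}$.

The derivative of $T_E$ at $\sigma$ is the operator $\mathcal L$ with $\widetilde{\mathcal L\nu}=K\rho_E*\sigma^{*(K-1)}*\nu$. We let it act on complex $\nu\in L^1(\R)$ with $\int\nu=0$. Convolution by a function in $L^1\cap L^2$, composed on either side with $\one_{[-1,1]}$, is compact on $L^1$ and on $L^2$. Inversion exchanges $[-1,1]$ with its complement. Hence $\mathcal L^2$ is compact.

\begin{lemma}\label{l:radius}
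The spectral radius of $\mathcal L$ is less than one.
\end{lemma}

\begin{proof}
Suppose that $\mathcal L\nu=\zeta\nu$ with $|\zeta|\ge1$. We represent $\nu$ as an infinitesimal motion of bounded hyperbolic speed.

The density $\tilde\nu$ is a Gaussian convolution, so it is entire and integrable on horizontal lines. For $k\ge0$, we may shift the contour in $\int e^{\iu kx}\nu(dx)=\int e^{-\iu k/x}\tilde\nu(x)\,dx$ to $\R+\iu$. Thus all derivatives of the Fourier transform of $\nu$ are bounded on $[0,\infty)$, and the same holds for $\sigma$. Consequently $e^k(\iu k)^{-1}\int e^{\iu kx}\tilde\nu(dx)$ agrees on $(0,\infty)$ with the Fourier transform of a Schwartz function $\omega$. This means that
\[
\tilde\nu(f)=\int_\R f'(x+\iu)\,\omega(x)\,dx
\]
for $f(\gamma)=e^{\iu k\gamma}$. By superposition and density, the identity holds for all $f\in\mathcal A$.

With a small probability, let $\tilde\Gamma=\mathsf C+\iu$ and let $\tilde D$ be a small multiple of $(1+\mathsf C^2)\omega(\mathsf C)$. Otherwise let $\tilde D=0$ and let $\tilde\Gamma$ be real, with the law that makes the overall Cauchy projection equal to $\tilde\sigma$. This is possible because $\tilde\sigma(x)\ge c/(1+x^2)$. Then $\Gamma=-1/\tilde\Gamma$ and $D=\tilde D/\tilde\Gamma^2$ satisfy, for some $\kappa>0$,
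\begin{equation}\label{e:rep}
|D|\le\Im\Gamma,\qquad\E f(\Gamma)=\sigma(f),\qquad\E[f'(\Gamma)D]=\kappa\nu(f)\qquad\text{for all }f\in\mathcal A .
\end{equation}

The laws satisfying \eqref{e:rep} form a convex set. It is compact, because $f'(\gamma)\Im\gamma$ vanishes at the boundary for $f\in\mathcal A$. It is preserved by the recursion of Lemma~\ref{l:rigid} with $\Gamma'=\Gamma$. Indeed, $|\hat D|\le|\hat\Gamma|^2\sum_j\Im\Gamma_j=\Im\hat\Gamma$. Also, $f(\hat\Gamma)$ belongs to $\mathcal A$ in each $\Gamma_j$, so the other two conditions follow by integrating one variable at a time.

By Schauder--Tychonoff, the set contains a fixed point. There $D=0$, either because $\Gamma$ is real or by Lemma~\ref{l:rigid}. So $\nu$ annihilates $\mathcal A$. The same holds for the eigenvector $\bar\nu$, and therefore $\nu=0$.
\end{proof}

\begin{lemma}\label{l:real}
The real solution $\sigma_E$ is unique, and $E\mapsto\sigma_E\in L^1$ is real-analytic. For every probability density $\sigma$, we have $\|\sigma-\sigma_E\|_1\le C\|\sigma-T_E\sigma\|_1$.
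\end{lemma}

\begin{proof}
Let $\sigma$ be a real solution. By Lemma~\ref{l:radius}, in an equivalent norm, $T_E$ is a strict contraction on small balls of unit-mass functions around $\sigma$. Each such ball is also preserved by $T_E^\eta$ for small $\eta$. The iterates $(T_E^\eta)^n\sigma$ converge weakly to $\mu_{E+\iu\eta}^\flat$. Hence $\sigma=\lim_{\eta\to0}\mu^\flat_{E+\iu\eta}$, which proves uniqueness.

Uniqueness and the $L^1$ form of \eqref{e:holder} imply that $\sigma_n\to\sigma_E$ in $L^1$ whenever $E_n\to E$ and $\|\sigma_n-T_{E_n}\sigma_n\|_1\to0$. The remaining claims now follow from the implicit function theorem, since $1-\mathcal L$ is invertible and $E\mapsto\rho_E\in L^1$ is entire.
\end{proof}

\subsection{The Transfer Operator}
We also use \eqref{e:P} for functions on the upper half-plane.

\begin{lemma}\label{l:weights}
The function $\Lambda$ is positive, real-analytic, and tends to zero at infinity. For each $E$ there are positive functions $\psi\le\psi^\sharp$ with the following properties.
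\begin{enumerate}
\item The function $\log(|\gamma+\iu|\psi(\gamma))$ is harmonic in $\bH$ and H\"older continuous on $\cH$. We have $\cP\psi=\Lambda\psi$ on $\R$ and $\cP\psi<\Lambda\psi$ on $\bH$.
\item The function $\psi^\sharp$ is smooth on $\bH$. We have $\cP\psi^\sharp=\Lambda\psi^\sharp$ and $\psi^\sharp\asymp\psi\log(1/\cW)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\cP=\mathcal CJ$, where $\mathcal Cf(x)=\int p_E(x+y)f(y)\,dy$ and $Jf(y)=|y|^{-1}f(1/y)$. The operator $J$ is unitary on $L^2$. As above, $\cP^2$ is compact, and $\cP$ has a strictly positive kernel. By Jentzsch's theorem \cite[Section V.6]{Sch74}, $\Lambda>0$ is an algebraically simple, strictly dominant eigenvalue with a positive eigenfunction $h$. It is analytic in $E$ because $p_E\in L^1$ is. Since $\|\mathcal C\one_{[-\eps,\eps]}\|\le C\sqrt\eps$, we have
\[
\|\cP^3\|\le\|\mathcal CJ\mathcal CJ\mathcal C\|\le C\sqrt\eps+\P(|U|\le2/\eps).
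\]
By \eqref{e:tail}, the last probability tends to zero as $|E|\to\infty$. So $\Lambda\to0$.

The equation $\Lambda h=\mathcal CJh$ shows that $h$ is bounded and Lipschitz. Hence $Jh(y)\le C/|y|$. Together with $Jh\in L^2$ and $p_E(x)\le C/(1+x^2)$, this gives $h(x)\le C/(1+|x|)$. So $Jh$ is bounded, and $Jh(y)=h(0)/|y|+O(y^{-2})$. Using the equation once more, we get $\Lambda h(x)=h(0)/|x|+O(x^{-2}\log|x|)$ as $|x|\to\infty$. Therefore $\log(|x+\iu|h(x))$ is H\"older continuous on $\R\cup\{\infty\}$. Its harmonic extension defines $\psi$.

For fixed $U$, put $\gamma'=(U-\gamma)^{-1}$ and $F_U(\gamma)=|\gamma'|\psi(\gamma')/\psi(\gamma)$. The function $\log F_U$ is harmonic in $\bH$ and continuous on $\cH$. By Jensen's inequality, $F_U$ is at most the Poisson average of its boundary values, so $\E F_U\le\Lambda$. Equality at a point of $\bH$ would make $F_U$ constant for almost every $U$. Letting $\gamma\to\infty$, the constant would not depend on $U$. Then $Jh(U-x)=c\,h(x)$ for all $x$ and almost all $U$, which forces $h$ to be constant. This proves (1).

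Let $\psi^\sharp(\gamma)$ be a large multiple of $\int h(x)|\gamma-x|^{-1}dx$. The substitution $x\mapsto1/x$ shows that applying $\cP$ replaces $h$ by $\mathcal CJh=\Lambda h$. The comparison in (2) follows from $h(x)\asymp|x+\iu|^{-1}$ after mapping $\bH$ to the disc.
\end{proof}

We define $\Psi(\Sigma)=\E_V[|\gamma'|\psi(\gamma')]$, where $\gamma'=(V-E-\Sigma)^{-1}$. The expression inside the expectation is comparable to $|V-E-\Sigma-\iu|^{-1}$. It is also bounded, subharmonic, and H\"older continuous in $\Sigma$, uniformly in $V$. In particular,
\[
\Psi(\Sigma)\asymp|\Sigma+\iu|^{-1},\qquad\cP\psi(\gamma)=\E\,\Psi(\gamma+X_2+\dots+X_K).
\]

Let $U_1,U_2,\dots$ be independent copies of $U$, and let $\gamma_j=(U_j-\gamma_{j-1})^{-1}$. Let $B_n$ be the product of the matrices $\big(\begin{smallmatrix}0&1\\-1&U_j\end{smallmatrix}\big)$ for $j=n,\dots,1$. Then
\begin{equation}\label{e:chain}
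B_n(\gamma_0,1)^T=(\gamma_1\cdots\gamma_n)^{-1}(\gamma_n,1)^T,\qquad\cP^nf(\gamma_0)=\E\big[|\gamma_1\cdots\gamma_n|f(\gamma_n)\big].
\end{equation}

\begin{lemma}\label{l:growth}
With infima over real unit vectors $v$, we have $\inf_v\P(\|B_nv\|<1)\ge c\Lambda^n/n$ for large $n$. For each $s\in(1,2)$, we have $\Lambda^{-n}\inf_v\E\|B_nv\|^{-s}\to\infty$.
\end{lemma}

\begin{proof}
Take $\gamma_0=\iu$ and put $b=\|B_n\|$. Then $|\gamma_1\cdots\gamma_n|\psi(\gamma_n)\asymp b^{-1}$ and $\cW(\gamma_n)\asymp b^{-2}$. So Lemma~\ref{l:weights}(2) gives $\E[b^{-1}\log2b]\asymp\Lambda^n$. The series $\sum_n\Lambda^{-n}\cP^n(\Lambda\psi-\cP\psi)(\iu)$ telescopes and converges. By Lemma~\ref{l:weights}(1), it follows that $\Lambda^{-n}\P(b\le r)\to0$ for each $r$. Therefore
\begin{equation}\label{e:escape}
\E[b^{-1}\log b;\,b>r]\ge c\Lambda^n\qquad\text{for all large }n,
\end{equation}
with $c$ independent of $r$.

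Now start from any boundary point $\gamma_0$, and restrict to $|U_1|,|U_2|,|U_3|\le20$. With probability at least $c$, we have $|\gamma_1|\le10$. Then $\gamma_2$ has density at least $c/x^2$ on $|x|\ge1/10$, and so $\gamma_3$ has density at least $c/(1+x^2)$. Thus, on an event where $\|B_3\|\le C$, the direction of $B_3v$ dominates a multiple of the uniform law.

Let $v'$ be a uniform direction. Given $B_n$, the event $\|B_nv'\|<1/C$ has probability at least $c/b$ when $b\ge2C$. The event $\|B_nv'\|\le2/b$ has probability at least $c/b^2$. Hence
\[
\P(\|B_{n+3}v\|<1)\ge c\,\E[b^{-1};b>2C],\qquad\E\|B_{n+3}v\|^{-s}\ge c\,\E b^{s-2}.
\]
The first claim follows from \eqref{e:escape}, because values $b>e^{C'n}$ contribute negligibly there for large $C'$. The second follows by taking $r$ large.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{t:tree}]
By Lemmas~\ref{l:real} and \ref{l:weights}, only (1) and (2) remain.

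Let $E\in\cD$, and suppose that $\mu_z\to\sigma_E$ along a sequence $z\to E$. Fix $n$ with $\beta:=\inf_v\P(\|B_nv\|<1)>2K^{-n}$, and fix $0<\alpha<K^{-2n}$. The variable $\cW(\Gamma(z))$ has no atoms, so we may choose $y=y(z)$ with $\mu_z(\cW>y)=\alpha$. Then $y\to0$.

Consider the path from a vertex $x$ of generation $n$ to the root. Along it, $\Gamma_x=\gamma_0$ evolves to the root value $\gamma_n$ as in \eqref{e:chain}. The $U_j$ are now complex with $\Im U_j<0$. They are i.i.d., independent of $\gamma_0$, and converge in law to $U$. We have $\cW(\gamma_n)\ge\cW(\gamma_0)\|B_nv\|^{-2}$, where $v$ is the unit vector along $(\gamma_0,1)$. It follows that
\[
\P\big(\cW(\gamma_n)>y\mid\gamma_0\big)\ge\beta-o(1)\qquad\text{uniformly over }\cW(\gamma_0)>y .
\]
To see this, pass to a subsequence along which $\gamma_0$ converges in $\cH$. If the limit lies on the boundary, use the definition of $\beta$. If it lies in $\bH$, the probability tends to one.

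The $K^n$ variables $\Gamma_x$ are independent, so Bonferroni's inequality gives $\alpha\ge K^n(\beta-o(1))\alpha-K^{2n}\alpha^2$. This is a contradiction. Hence $\mu_z$ converges to the unique non-real solution $\mu_E$, and Lemma~\ref{l:moments} gives the moment bounds. Applying \eqref{e:diag} to limit laws of $(\Gamma(z),\Gamma(z'))$ gives convergence in probability.

Now let $E\notin\cD$, and put $\delta=\dd(\mu,T_z\mu)+|z-E|$. Replacing $\mu$ by $T_z\mu$ and using \eqref{e:holder}, we may assume that $\mu$ and $\mu^\flat$ satisfy \eqref{e:tail} and that $\dd(\mu,T_E\mu)\le C\delta^c$. Then $\|T_E\mu^\flat-T_E^2\mu^\flat\|_1\le C\delta^c$, and Lemma~\ref{l:real} gives $\dd(\mu^\flat,\sigma_E)\le C\delta^c$.

It remains to show that $\mu$ is nearly real. The function $f(\gamma)=\sqrt{\Im\gamma}\,\psi(\gamma)$ is H\"older continuous on $\cH$. For independent $\Gamma_j\sim\mu$ with imaginary parts $Y_j$,
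\[
T_E\mu(f)=\E\Big[\Big(\sum Y_j\Big)^{1/2}\Psi\Big(\sum\Gamma_j\Big)\Big]\le K\E\Big[\sqrt{Y_1}\,\Psi\Big(\sum\Gamma_j\Big)\Big]-c\,\E\frac{\sqrt{Y_1\wedge Y_2}}{|\iu+\sum\Gamma_j|}.
\]
By subharmonicity, the first term on the right can only increase when $\Gamma_2,\dots,\Gamma_K$ are given the law $\mu^\flat$. Replacing that law by $\sigma_E$ costs $C\delta^c$, since $\E\sqrt{Y_1}\le C$. So this term is at most $K\Lambda\mu(f)+C\delta^c$. As $K\Lambda\le1$, the last expectation is at most $C\delta^c$. By \eqref{e:tail}, we obtain $\P(Y_1>\delta^{c})\le C\delta^{c}$ with a smaller $c$. Hence $\dd(\mu,\mu^\flat)\le C\delta^c$.
\end{proof}

\section{Open Graphs and the Local Law}\label{s:open}

\subsection{Preliminaries}
A random \emph{open graph} of size $(n,\ell)$ has $n$ vertices, each with $d$ half-edges and an independent potential. A uniformly random ordered $\ell$-tuple of distinct half-edges is left unpaired; these are the \emph{ports}. The other half-edges are paired uniformly. Port $a$ sits at a vertex $x_a$ and contributes an \emph{absorber} $-\iu$ to the potential there. Let $\hG$ be the resolvent of the resulting matrix at $z\in\bH$, and put $Q_{ab}=\hG_{x_ax_b}$. The Ward identity now gives $\Im Q\ge Q^*Q$, so
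\begin{equation}\label{e:Q}
\|Q\|\le1 .
\end{equation}
Let $\gamma_a$ be the diagonal resolvent entry at $x_a$ when the absorber of port $a$ is removed. Then $Q_{aa}=\gamma_a/(1-\iu\gamma_a)$, and this map is bi-Lipschitz on $\cH$. The \emph{population} is $\mu=\ell^{-1}\sum_a\delta_{\gamma_a}$.

A port is \emph{regular} if its vertex has no loop and no other port. Delete the vertex $x=x_\ell$, and declare the half-edges that were paired with it to be a new set $B$ of ports. Given the numbers of loops and ports at $x$, the result is a random open graph of size $(n-1,\ell')$, independent of $V_x$, with $|\ell'-\ell|\le d$. We mark its quantities with primes. If port $\ell$ is regular, then $|B|=K$ and $\ell'=\ell+d-2$.

Removing the absorbers in $B$ turns $Q'_{BB}$ into $M=(1+\iu Q'_{BB})^{-1}Q'_{BB}$. With $\kappa=(1-\iu M)\one$, the Schur complement formula gives
\begin{equation}\label{e:column}
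\hG\delta_x=\hG_{xx}\Big(\delta_x+\sum_{b\in B}\kappa_b\hG'\delta_{x_b}\Big),\qquad\hG_{xx}\kappa_b=\hG_{xx}-\iu\hG_{xx_b}.
\end{equation}
In the regular case it also gives $\gamma_\ell=(V_x-z-\one^TM\one)^{-1}$.

Let $1\le u\le\ell^{1/10}$. If $|\gamma_b'|\le2u$ and $|Q'_{bb'}|\le\ell^{-1/4}$ for all distinct $b,b'\in B$, then
\begin{equation}\label{e:M}
\|M-\diag(\gamma_b')\|\le Cu^2\ell^{-1/4}.
\end{equation}
Given the smaller graph up to the order of its ports, $B$ is a uniformly random tuple. By \eqref{e:Q}, the condition on $Q'_{bb'}$ fails with conditional probability at most $C\ell^{-1/2}$, even if one element of $B$ is also given.

We will also use the following identity. If $M_r=(1+G_r\Delta)^{-1}G_r$ for $r=0,1$, then
\begin{equation}\label{e:pert}
M_1-M_0=(1-M_1\Delta)(G_1-G_0)(1-\Delta M_0).
\end{equation}

\subsection{The Approximate Recursion}
\begin{lemma}\label{l:pop}
There is $c>0$ such that $\P(\dd(\mu,T_z\mu)>\ell^{-c})\le C_m\ell^{-m}$ for all $m$, all $\ell\le\sqrt n$, and all $z$ in a bounded subset of $\bH$. The same holds for the population of pairs $(\gamma_a(z),\gamma_a(z'))$, where the recursion uses the same $V$ in both coordinates.
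\end{lemma}

\begin{proof}
The two cases have the same proof, which uses the exchangeability method of \cite{Cha07}. Let $u=\ell^{1/20}$ and $\delta=Cu^2\ell^{-1/4}$. On the common ports, $Q-Q'$ has rank at most $K+1$ and norm at most $2$. Hence $\sum_a|Q_{aa}-Q'_{aa}|\le C$ and $\dd(\mu,\mu')\le C/\ell$.

Let $f$ and $\Theta$ be bounded, $Cu^2$-Lipschitz functions on $\cH$ and on the space of laws, respectively. Suppose that in the regular case, given the smaller graph up to the order of its ports, the mean of $f(\gamma_\ell)$ is at most $\Theta(\mu')+\delta$. Put $F=\mu(f)-\Theta(\mu)$. Exchangeability gives
\[
\E F_+^{m+1}=\E\big[F_+^m\,(f(\gamma_\ell)-\Theta(\mu))\big].
\]
On the regular event, replace $\mu$ by $\mu'$, which changes $F$ by at most $\delta$, and apply the assumption. With $\iota$ denoting the fraction of irregular ports, we obtain
\[
\E F_+^{m+1}\le C_m\delta\,\E(F_++\delta)^{m-1}+C\,\E[F_+^m\iota].
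\]
Any $k$ given ports are all irregular with probability at most $C_k(\ell/n)^{k/2}$, so $\|\iota\|_{m+1}\le C_m\ell^{-1/2}$. Therefore $\|F_+\|_{m+1}\le C_m\sqrt\delta$.

Let $g$ be a cutoff that vanishes for $|\gamma|\le u$ and equals one for $|\gamma|\ge2u$. Averaging over $V_x$, we may first take $f=g$ and $\Theta=C/u$. Next, for a $1$-Lipschitz $f$ with $|f|\le1$, \eqref{e:M} allows us to take
\[
\Theta(\mu)=K\mu(g)+\int\E_Vf\Big(\frac1{V-z-\sum_j\gamma_j}\Big)\prod_{j=1}^K(1-g(\gamma_j))\,\mu(d\gamma_j).
\]
Together these give $|\mu(f)-T_z\mu(f)|\le\ell^{-c}$ outside an event of probability $C_m\ell^{-m}$. A union bound over a partition of unity at scale $\ell^{-c'}$, with $c'$ much smaller than $c$, completes the proof.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{p:deloc}]
For a half-edge $a$ of the configuration model, let $\hat\gamma_a(z)$ be the value of port $a$ when only its own edge is opened. Let $\hat\mu(z)$ be the empirical law of these values over all half-edges.

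Let $z=E+\iu\eta$ with $\eta\le1$ and $L=N\eta$ large. Open $\ell/2$ uniformly random edges, where $\ell\asymp L^{1/10}$. This gives a random open graph of size $(N,\ell)$. Let $G_1$ be the matrix of entries of $G$ at the ports, and let $G_0$ be its part within single edges. The Ward identity and Lemma~\ref{l:standard}(1) give $\E\|G_1-G_0\|^2\le C\ell^2/L$.

Apply \eqref{e:pert} with $\Delta$ equal to $-\iu$ plus the pairing matrix of the opened edges. Then $M_1=Q$, and the blocks of $M_0$ are the matrices obtained by opening each edge alone. By \eqref{e:Q}, $\|Q-M_0\|\le9\|G_1-G_0\|$. So the population $\mu$ is close to a random sample from $\hat\mu(z)$. Together with Lemma~\ref{l:pop}, this gives
\begin{equation}\label{e:approx}
\dd(\hat\mu(z),\mu)+\dd(\mu,T_z\mu)\le L^{-c}\qquad\text{with probability at least }1-CL^{-c}.
\end{equation}

Fix $0<\delta<\dd(\mu_E,\sigma_E)/4$. By compactness and Theorem~\ref{t:tree}, there are $\eta_0$ and $L_0$ such that, for $L_0/N\le\eta\le\eta_0$, the event in \eqref{e:approx} places $\hat\mu(z)$ within $\delta$ of $\mu_E$ or of $\sigma_E$. For $\eta=\eta_0$ small and fixed, $\hat\mu(z)$ converges to $\mu_z$, so the first alternative holds.

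Each $\hat\gamma_a$ is a holomorphic self-map of $\bH$. By the Schwarz--Pick lemma, $\hat\mu(z)$ moves by at most $\delta$ when $\eta$ changes by a factor at most $1+c\delta$. On a geometric grid with such ratio from $\eta_0$ down to $L/N$, the failure probabilities in \eqref{e:approx} sum to at most $C_\delta L^{-c}$. So the first alternative persists. Hence $\hat\mu(E+\iu\eta)\to\mu_E$ in probability whenever $\eta\to0$ and $N\eta\to\infty$.

Now take $z=E+\iu\eta$ and $z'=E+\iu\eta'$, and choose $\ell$ according to the smaller height. By Lemma~\ref{l:pop}, every limit of the population of pairs is an invariant coupling of $\mu_E$ with itself. By \eqref{e:diag}, $\gamma_a(z)-\gamma_a(z')\to0$ in probability. Let $a,\bar a$ be the ports of one opened edge. Exchangeability and \eqref{e:Q} give $Q_{a\bar a}\to0$. Inverting the relation between $M_0$ and $G_0$, we get $G_{x_ax_a}=(\gamma_a^{-1}-\gamma_{\bar a})^{-1}+o(1)$ in probability, at both $z$ and $z'$. Since $x_a$ is a uniform vertex, the claim follows.
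\end{proof}

\section{Resolvent Estimates in the Localized Phase}\label{s:loc}

In this section we prove Proposition~\ref{p:loc}. Thus $K\Lambda\le1$ and $z=E+w/N$, and constants may depend on $w$. Put $\ell_0=2\lceil N^{1/100}\rceil$. All open graphs have $N/2\le n\le N$ and $\ell_0/4\le\ell\le4\ell_0$. By Lemma~\ref{l:pop} and Theorem~\ref{t:tree}(2),
\begin{equation}\label{e:popreal}
\P\big(\dd(\mu,\sigma_E)>\ell^{-c}\big)\le N^{-30}.
\end{equation}

\subsection{The Balance Inequality}
We treat two cases at once.
\begin{enumerate}
\item[(a)] The operator $\omega$ is the projection onto $\delta_{x_1}$, the scale is $\theta=N^{-1}$, and $A\ge1$ is arbitrary.
\item[(b)] The operator $\omega$ is multiplication by $\sqrt{\Im z}$, the scale is $\theta=N^{-1/2}$, and $A=1$.
\end{enumerate}
For a port $a\ne1$, define the vectors
\[
q_a=\omega\hG\delta_{x_a},\qquad\tau_a=(1-\iu\gamma_a)q_a .
\]
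Thus $\tau_a$ is the value of $q_a$ when the absorber of port $a$ is removed. The Ward identity gives $\|q_a\|\le1$ and $\|q_a\|^2\le\|\tau_a\|^2\le\Im\gamma_a$.

Let $\psi_A=\min(\psi^\sharp,A\psi)$, so that $\psi_1=\psi$, and define $\Psi_A$ from $\psi_A$ as before. By Lemma~\ref{l:weights}, $\cP\psi_A\le\Lambda\psi_A$. The ratio $\psi_A/\psi$ is H\"older continuous on $\cH$ and equals $A$ near the boundary. Moreover, $\sqrt{\Im\gamma}\,\psi_A(\gamma)\le C$ uniformly in $A$. Set
\[
\Phi_A(n,\ell)=\E\big[\|\tau_\ell\|\psi_A(\gamma_\ell)\big],\qquad\mm(n,\ell)=\E\|q_\ell\|,\qquad\mm^*=\max_{|\ell'-\ell|\le d}\mm(n-1,\ell').
\]
Then $c\,\mm\le\Phi_A\le CA\,\mm$.

Let $\E'$ denote expectation for size $(n-1,\ell+d-2)$; we omit primes on the variables inside it. Let $B$ be a set of $K$ ports other than port $1$, let $b\in B$, and define
\[
\Sigma=\sum_{a\in B}\gamma_a,\qquad\fD=\sum_{a\in B}\|\tau_a\|-\Big\|\sum_{a\in B}\tau_a\Big\|\ge0 .
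\]
Put $u=\ell^{c_0}$ with $c_0$ small. Let $\cE$ be the event that $|\gamma_a|\le u$ and $|Q_{aa'}|\le\ell^{-1/4}$ for all distinct $a,a'\in B$.

\begin{lemma}\label{l:balance}
There are $C,c>0$, independent of $A$, such that for large $N$,
\[
\Phi_A(n,\ell)\le K\,\E'\big[\|\tau_b\|\cP\psi_A(\gamma_b)\big]-\E'\big[\fD\,\Psi_A(\Sigma)\one_\cE\big]+C\theta+C_A\ell^{-c}\mm^* .
\]
\end{lemma}

\begin{proof}
Delete $x=x_\ell$. In case (a), the event $x=x_1$ has probability at most $C/N$, and it contributes at most $C\theta$ because $\|\tau_\ell\|\psi_A(\gamma_\ell)\le C$. Off this event, $\omega\delta_x=0$. In case (b), the term $\delta_x$ in \eqref{e:column} contributes at most $C\theta$.

We first control rare events. The vector $q_b'$ depends on $v=V_{x_b}$ only through the scalar factor $Q'_{bb}=(v-\zeta)^{-1}$, where $\Im\zeta\ge1$. Its norm is therefore within a factor $1+|v|$ of its value at $v=0$. Hence, for $s\in[1,2]$, under the law weighted by $\|q_b'\|^s$, the conditional density of $V_{x_b}$ is bounded. Under this weighted law, $|\gamma'_b|>u$ has probability at most $C/u$. Combining this with \eqref{e:popreal} for the other ports of $B$, and with \eqref{e:Q}, we get
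\begin{equation}\label{e:bad}
\E'\big[\|q_b\|^s\one_{\cE^c}\big]\le Cu^{-1}\E'\|q_b\|^s+N^{-30}.
\end{equation}
The absorber at $x$ gives $|\hG_{xx}|\le1$ and $|\hG_{xx_b}|^2\le\Im\hG_{x_bx_b}$. By \eqref{e:column} and Lemma~\ref{l:standard}(1), the coefficient $\hG_{xx}\kappa_b$ has bounded second moment under the weighted law.

Now apply Cauchy--Schwarz under that law. The irregular event, which has probability at most $C\ell/N$, contributes at most $C_A(\ell/N)\mm^*$. By \eqref{e:bad}, the regular part of $\cE^c$ contributes at most $C_A(u^{-1/2}\mm^*+N^{-15})$.

On the regular part of $\cE$, \eqref{e:M} gives
\begin{equation}\label{e:good}
\gamma_\ell^{-1}=V_x-E-\Sigma+O(u^2\ell^{-1/4}),\qquad\tau_\ell=\gamma_\ell\Big(\omega\delta_x+\sum_{a\in B}\tau_a'+O(u^2\ell^{-1/4})\sum_{a\in B}\|q_a'\|\Big),
\end{equation}
and $\|\tau_a'\|\le2u\|q_a'\|$. We use H\"older continuity and average over $V_x$. For $c_0$ small, up to an error $C_A\ell^{-c}\mm^*$, this event contributes at most
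\[
\E'\Big[\Big\|\sum_{a\in B}\tau_a\Big\|\Psi_A(\Sigma)\one_\cE\Big]=K\,\E'\big[\|\tau_b\|\Psi_A(\Sigma)\one_\cE\big]-\E'\big[\fD\,\Psi_A(\Sigma)\one_\cE\big].
\]
In the first term on the right, keep only the restriction $|\gamma_b|\le u$, and average over the other $K-1$ ports. By \eqref{e:popreal}, $\Psi_A(\Sigma)$ is replaced by $\cP\psi_A(\gamma_b)+O_A(\ell^{-c})$, outside an event of probability $N^{-30}$. For $c_0$ small, the resulting error is again of the stated size.
\end{proof}

\subsection{An A Priori Bound}
\begin{lemma}\label{l:apriori}
For every $\eps>0$ and all large $N$, we have $\mm(n,\ell)\le N^\eps\theta$ whenever $n\ge3N/4$ and $\ell_0/2\le\ell\le2\ell_0$.
\end{lemma}

\begin{proof}
Fix $s>1$ with $s-1$ small. We construct a quantity $\Phi^\circ\asymp\mm$ such that
\begin{equation}\label{e:contract}
\Phi^\circ(n,\ell)\le(1-cN^{1-s})\,\Phi^\circ(n-1,\ell+d-2)+C\theta+C\ell^{-c}\mm^* .
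\end{equation}
This suffices. For $s-1$ small we have $\ell^{-c}\ll N^{1-s}$, and we may iterate $N^{2(s-1)}$ times, maximizing over the sizes reached at each step. Since $\Phi^\circ\le C$, this gives $\mm\le CN^{s-1}\theta$.

If $K\Lambda<1$, then $\Phi^\circ=\Phi_1$ works, by Lemma~\ref{l:balance}. Assume now that $K\Lambda=1$. By Lemma~\ref{l:growth}, monotone convergence, and compactness, there are $r$ and $M_0$ such that
\[
K^r\,\E\Big[\|B_rv\|^{-s};\max_{j\le r}|U_j|\le M_0\Big]\ge2\qquad\text{for all real unit }v .
\]
Let $\cP_s$ be defined as in \eqref{e:P}, with the weight $|U-\gamma|^{-s}\one_{|U|\le M_0}$. Put $\chi_0=(1+|\gamma|^2)^{-s/2}$ and $\chi=\sum_{j<r}(K\cP_s)^j\chi_0$. Then $\chi/\chi_0$ is positive and continuous on $\cH$. By \eqref{e:chain}, $K\cP_s\chi\ge\chi+\chi_0\ge(1+c)\chi$ on the boundary.

We bound $\Upsilon=\E[\|\tau_\ell\|^s\chi(\gamma_\ell)]\asymp\E\|q_\ell\|^s$ from below. Keep only the regular part of $\cE$, and use \eqref{e:good}. The vector $\omega\delta_x$ is orthogonal to the other terms and may be dropped. Put $\mathcal X(\Sigma)=\E_V[|\gamma'|^s\chi(\gamma')]\asymp|\Sigma+\iu|^{-s}$, where $\gamma'=(V-E-\Sigma)^{-1}$. Uniform continuity gives
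\[
\Upsilon\ge(1-o(1))\,\E'\Big[\Big\|\sum\tau_a\Big\|^s\mathcal X(\Sigma)\one_\cE\Big]-o(1)\Upsilon' .
\]
By convexity, $\|\sum\tau_a\|^s\ge\sum\|\tau_a\|^s-s(\sum\|\tau_a\|)^{s-1}\fD$. Since $\sum\|\tau_a\|\le\sqrt{K\Im\Sigma}$, we also have $(\sum\|\tau_a\|)^{s-1}\mathcal X(\Sigma)\le C\Psi(\Sigma)$.

Next, average over the ports of $B$ other than $b$. By Fatou's lemma and compactness of $\cH$, there is $w_0>0$ with the following property. For large $N$, the average of $K\mathcal X(\Sigma)\one_\cE$ is at least $(1+c)\chi(\gamma_b)$, provided that $\cW(\gamma_b)\le w_0$, $|\gamma_b|\le u$, and $\dd(\mu',\sigma_E)\le\ell^{-c}$. Set
\[
D_1=\E'[\fD\,\Psi(\Sigma)\one_\cE],\qquad D_2=\E'\big[\|q_b\|;\,\cW(\gamma_b)>w_0\big].
\]
Using \eqref{e:bad} and $\|q_b\|^s\le\|q_b\|$, we conclude that
\[
\Upsilon\ge(1+c)\Upsilon'-CD_1-CD_2-N^{-20}.
\]
On the other hand, $K\cP\psi\le(1-c)\psi$ on the compact set $\{\cW\ge w_0\}$. So Lemma~\ref{l:balance} gives
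\[
\Phi_1\le\Phi_1'-D_1-cD_2+C\theta+C\ell^{-c}\mm^* .
\]
For a small constant $\eps_0$, the quantity $\Phi^\circ=\Phi_1-\eps_0\Upsilon$ is comparable to $\mm$, and it satisfies
\[
\Phi^\circ\le(\Phi^{\circ})'-c\Upsilon'+C\theta+C\ell^{-c}\mm^* .
\]
By Jensen's inequality, $\Upsilon'\ge c(\mm')^s\ge c(\theta^{s-1}\mm'-\theta^s)$. This proves \eqref{e:contract}.
\end{proof}

\subsection{Typical Amplitudes}
\begin{lemma}\label{l:typical}
Fix $k$ and $A$. There is $j=j(N)$ with $k\le j\le\ell_0/(4d)$ such that, for size $(N-j,\ell_0+j(d-2))$ and every $r>0$,
\[
\limsup_{N\to\infty}\P(\|q_b\|>r\theta)\le\delta(Ar).
\]
Here the function $\delta$ does not depend on $A$, and $\delta(x)\to0$ as $x\to\infty$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:balance} to $N^{2\eps}$ consecutive sizes of this form, with $\eps$ small. Use $K\cP\psi_A\le\psi_A$ and sum. By Lemma~\ref{l:apriori}, the error terms and the boundary term are $o(\theta)$ per step. Hence some $j$ satisfies $\E[\fD\,\Psi_A(\Sigma)\one_\cE]\le C\theta$, with $C$ independent of $A$.

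By \eqref{e:popreal}, $\P(\cE)\to1$ and $\Sigma$ converges in law to $\sigma_E^{*K}$. Also $\Psi_A(\Sigma)=A\Psi(\Sigma)$ when $\Im\Sigma$ is small, because $\cW(\gamma')\le\Im\Sigma$. Splitting according to whether $|\Sigma+\iu|\le\sqrt{Ar}$, we obtain
\begin{equation}\label{e:deficit}
\P(\fD>r\theta)\le C(Ar)^{-1/2}+o(1).
\end{equation}

We now show that large amplitudes force cancellation. Let $\alpha=\P(\|q_b\|>r\theta)$, and take $b'\in B$ different from $b$. Write $\gamma_b=(V_{x_b}-\zeta)^{-1}$, where $\zeta$ does not depend on $V_{x_b}$. Then $\Im\zeta\to0$ in probability. By exchangeability and Jensen's inequality, the event
\[
\|q_b\|>r\theta,\qquad\|q_{b'}\|>r\theta,\qquad|\zeta|\le M
\]
has probability at least $\alpha^2-C/M-o(1)$.

Replace $V_{x_b}$ by an independent copy $\hat V$, which preserves the law. The vector $\tau_b$ becomes $\hat\tau_b=\tau_b(V_{x_b}-\zeta)/(\hat V-\zeta)$. The vector $\tau_{b'}$ changes by $o(\theta)$ in probability. This follows from the resolvent identity, since $|Q_{bb'}|\le\ell^{-1/4}$ and $\|q_b\|+\|q_{b'}\|\le N^{2\eps}\theta$ with high probability.

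On the event above, each of the alternatives $\hat V-\Re\zeta\in[1,2]$ and $\hat V-\Re\zeta\in[-2,-1]$ has conditional probability at least $c_M>0$. Both give $\|\hat\tau_b\|\ge\|q_b\|/3$. For one of them, $\Re\langle\hat\tau_b,\tau_{b'}\rangle\le o(1)\|\hat\tau_b\|\|\tau_{b'}\|$, and then the new value of $\fD$ exceeds $cr\theta$. Thus
\[
\P(\fD>cr\theta)\ge c_M(\alpha^2-C/M)-o(1).
\]
Compare this with \eqref{e:deficit} and optimize over $M$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{p:loc}]
Take $j$ from Lemma~\ref{l:typical}. In the configuration model, delete the vertices $1,\dots,j$ and open $\ell_0/2-j$ uniformly random further edges. With probability $1-o(1)$, the deleted vertices span no edge. On that event we obtain a random open graph of the size in the lemma.

Let $G^{(S)}$ be the resolvent of the original graph with $S$ deleted. To recover it, first add $k+1,\dots,j$ as isolated vertices with absorbers. Extend the matrix $Q$ to these vertices. Then add the perturbation $\Delta$ that removes all absorbers and restores all edges not meeting $S$. We have $\|\Delta\|\le C$, and each port adjacent to $S$ forms a $1\times1$ block of $\Delta$ equal to $\iu$. On our index set, $G^{(S)}$ equals $M_1=(1+Q\Delta)^{-1}Q$. Let $M_0$ be defined likewise from the diagonal part $Q_0$ of $Q$.

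Lemmas~\ref{l:apriori} and \ref{l:standard}(2) show that, with high probability,
\[
\|Q-Q_0\|\le N^{-0.95},\qquad\|M_1\|\le N^{0.05},\qquad\max_a\|\hG\delta_{x_a}\|\le N^{0.02}.
\]
Since $(1+Q\Delta)^{-1}=1-M_1\Delta$, it follows that $\|M_0\|\le CN^{0.05}$. Then \eqref{e:pert} gives $\|M_1-M_0\|\le N^{-0.8}$, and a second application gives
\[
M_1-M_0=(1-M_0\Delta)(Q-Q_0)(1-\Delta M_0)+o(1/N).
\]
The columns of $G^{(S)}$ on the index set are those of $\hG$, multiplied on the right by $1-\Delta M_1$. Hence, for distinct ports $a,b$ adjacent to $S$,
\begin{gather*}
G^{(S)}_{x_ax_a}=\gamma_a+o(1),\qquad G^{(S)}_{x_ax_b}=(1-\iu\gamma_a)Q_{ab}(1-\iu\gamma_b)+o(1/N),\\
\|G^{(S)}\delta_{x_a}\|=|1-\iu\gamma_a|\,\|\hG\delta_{x_a}\|+o(1).
\end{gather*}
By \eqref{e:popreal}, these $\gamma_a$ converge to independent samples of $\sigma_E$. The left sides do not depend on $j$ or $A$. So case (a) of Lemma~\ref{l:typical}, with $A\to\infty$, gives $NG^{(S)}_{x_ax_b}\to0$ in probability. Case (b), with $r\to\infty$, shows that $\|G^{(S)}\delta_{x_a}\|$ is tight.

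The entry $(\Sigma_S)_{xy}$ is the sum of $G^{(S)}_{x_ax_b}$ over the ports $a$ adjacent to $x$ and $b$ adjacent to $y$. So the off-diagonal entries of $\Sigma_S$ are $o(1/N)$. By the Schur complement formula, $(\Sigma_S)_{xx}=\Sigma_x+o(1/N)$. Taking $k=2$ gives the convergence of the empirical law. Taking $k=1$ and using the Ward identity gives the tightness of $N\Im\Sigma_1$.
\end{proof}

\section{Gaussian Waves}\label{s:waves}

Throughout this section $E\in\cD$. We write $\star$ for the set consisting of $o$ and its neighbors, and $e$ for an edge at $o$. Shannon entropy is denoted by $\mathsf H$ and differential entropy by $\mathsf h$.

\subsection{Counting Labelings}
Order the half-edges at each vertex uniformly at random. This identifies the universal cover rooted at any vertex with $\bT$. The \emph{local law} of a family of functions on $[N]$ is the empirical law of their lifts to $\bT$, over all choices of the root.

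Let $v^r_x$ record which of $2^r$ consecutive intervals of equal probability contains $V_x$. Given $\chi\in\{-M,\dots,M\}^N$, label each vertex by $v^r$ on its ball of radius $r+1$ together with $\chi$ on its star. This determines a label on each of its half-edges, namely $v^r$ on the $r$-neighborhood of the edge together with $\chi$ at the two endpoints. Let $p$ and $p_e$ be the empirical laws of the two kinds of labels.

There are at most $e^{N\mathsf H(p)}$ assignments of vertex labels with law $p$. Each agrees with the potential with probability at most $2^{-rN}$. By Stirling's formula, each is compatible with the pairing with probability at most $\exp(-\frac d2N\mathsf H(p_e)+O(\log N))$. There are polynomially many $p$. By Markov's inequality and Borel--Cantelli, almost surely under any coupling, for all $r$ and $M$, all large $N$, and all $p$,
\begin{equation}\label{e:count}
\#\{\chi\text{ with label law }p\}\le\exp\Big(N\big(\mathsf H(p)-\tfrac d2\mathsf H(p_e)-r\log2\big)+\sqrt N\Big).
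\end{equation}
Call a deterministic sequence of ordered graphs and potentials \emph{generic} if it satisfies \eqref{e:count}, has $\sum_xV_x^2=O(N)$, and converges locally to $\bT$ with i.i.d.\ potential.

\begin{proposition}\label{p:wave}
On a generic sequence, let $\phi_N\in\R^N$ satisfy $\|\phi_N\|^2=O(N)$ and $\|(H_N-E)\phi_N\|^2=o(N)$. Suppose that the local law of $(V_N,\phi_N)$ converges to the law of a pair $(V,\phi)$ that is invariant under automorphisms of $\bT$. Then there is a constant $a\ge0$ such that, given $V$, the variable $\phi_o$ is Gaussian with variance $aY_E$.
\end{proposition}

\subsection{The Entropy Inequality}
Let $\chi_N\in\mathbb Z^N$ be random with $\E\|\chi_N\|^2=O(N)$. Suppose that the local law of $(V_N,\chi_N)$ converges in probability to an invariant law of $(V,\chi)$. We claim that
\begin{equation}\label{e:bethe}
\limsup_{N\to\infty}N^{-1}\mathsf H(\chi_N)\le\mathsf H(\chi_\star\mid V)-\tfrac d2\mathsf H(\chi_e\mid V).
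\end{equation}
Suppose first that $\chi_N$ is bounded. With high probability, it lies in one of the sets counted in \eqref{e:count} with $p$ near its limit. The size of the $(r+1)$-ball exceeds $\frac d2$ times the size of the $r$-neighborhood of $e$ by exactly one. So in the limit the contribution of $v^r$ cancels $r\log2$, leaving entropies conditioned on $v^r$ in these two neighborhoods. Letting $r\to\infty$ gives \eqref{e:bethe}. In general, truncate $\chi_N$ at $\pm M$. An integer variable with small absolute mean has small entropy, so the truncation changes both sides by an amount that vanishes as $M\to\infty$.

Fix $z=E+\iu\eta$. Let $\xi_N$ be a centered Gaussian vector with covariance $\Im G(z)$. Let $\xi$ be the centered Gaussian field on $\bT$ with covariance $\Im R(z)$, independent of $\phi$ given $V$. Resolvent entries at fixed $z$ converge with the graph. By the Ward identity, the values of $\xi_N$ near two uniform vertices are asymptotically independent. So the local law of $(V_N,\phi_N+\xi_N)$ converges in probability to that of $(V,\phi+\xi)$.

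Apply \eqref{e:bethe} to $\lfloor2^m(\phi_N+\xi_N)\rfloor$ and let $m\to\infty$. The terms $m\log2$ cancel, because $(d+1)-\frac d2\cdot2=1$. Since $\mathsf h(\phi_N+\xi_N)=\mathsf h(\xi_N)$, we obtain
\begin{equation}\label{e:hineq}
\limsup_{N\to\infty}N^{-1}\mathsf h(\xi_N)\le\mathsf h(\phi_\star+\xi_\star\mid V)-\tfrac d2\mathsf h(\phi_e+\xi_e\mid V).
\end{equation}

We next show that \eqref{e:hineq} is an equality when $\phi=0$. Put $S_{y\to o}=\Im(-1/\Gamma_{y\to o})$. For $B=\star$ and $B=e=\{o,y\}$, we have
\begin{equation}\label{e:cov}
\Im R_{BB}=R_{BB}\,\mathsf S_B\,R_{BB}^*,\qquad\mathsf S_\star=\diag\big(\eta,(S_{y\to o})_{y\sim o}\big),\qquad\mathsf S_e=\diag(S_{o\to y},S_{y\to o}).
\end{equation}
Also $\det\Im G=\eta^N|\det G|^2$. So it suffices to check that
\[
\lim_{N\to\infty}N^{-1}\log|\det G|=\E\log|\det R_{\star\star}|-\tfrac d2\E\log|\det R_{ee}| .
\]
Write $\Gamma=\Gamma_{y\to o}$ and $\check\Gamma=\Gamma_{o\to y}$. Then $\det R_{\star\star}=R_{oo}\prod_y\Gamma_{y\to o}$ and $\det R_{ee}=\Gamma\check\Gamma/(1-\Gamma\check\Gamma)$. The right side is therefore the real part of $\E\log R_{oo}+\frac d2\E\log(1-\Gamma\check\Gamma)$. Using $R_{oo}=\check\Gamma/(1-\Gamma\check\Gamma)$, the derivative of this function in $z$ is
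\[
\E[R_{oo}(1+d\,\partial_z\Gamma)]-d\,\E[R_{oo}\partial_z\Gamma]=\E R_{oo}.
\]
The left side is the real part of $-\int\log(\lambda-z)\fn(\lambda)\,d\lambda$, which has the same derivative. Both sides are $-\log\eta+o(1)$ as $\eta\to\infty$, so they agree.

Let $I_B$ be the mutual information between $\phi_B$ and $\phi_B+\xi_B$, given $V$. We have shown that
\begin{equation}\label{e:info}
I_\star\ge\tfrac d2I_e .
\end{equation}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{p:wave}]
The field $\phi$ solves the eigenvalue equation. So $\phi_\star$ lies in the $d$-dimensional space $\mathcal V=\{f:(V_o-E)f_o=\sum_{y\sim o}f_y\}$. Put $\zeta_{y\to o}(f)=(f_y-\Gamma_{y\to o}f_o)/\sqrt{\Im\Gamma_{y\to o}}$. By \eqref{e:cov}, the inverse covariances of $\xi_\star$ and $\xi_e$ define, on $\mathcal V$ and $\R^2$, the quadratic forms
\[
\mathcal Q_\star(f)=\eta f_o^2+\sum_{y\sim o}|\zeta_{y\to o}(f)|^2,\qquad\mathcal Q_e(f)=|\zeta_{y\to o}(f)|^2+|\zeta_{o\to y}(f)|^2 .
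\]
Given $V$, the mutual information depends on the noise only through $\mathcal Q_B$, and it does so continuously. It is at most $C\log(1+\|\mathcal Q_B\|\,\E[|\phi_B|^2\mid V])$. By Theorem~\ref{t:tree}(1), the forms converge as $\eta\to0$, and this bound is uniformly integrable. Thus \eqref{e:info} holds at $\eta=0$, which we assume from now on. By \eqref{e:cov}, $\xi_\star$ is then the standard Gaussian vector for $\mathcal Q_\star$ on $\mathcal V$, and its restriction $\xi_e$ is standard for $\mathcal Q_e$.

For $s\in(0,1)$, let $\varphi=\sqrt s\,\phi+\xi$ and $m_B=\E[\phi_B\mid V,\varphi_B]$. The identity of Guo, Shamai, and Verd\'u \cite{GSV05} states that $I_B=\frac12\int_0^1\E\,\mathcal Q_B(\phi_B-m_B)\,ds$. By orthogonality of conditional expectations and invariance,
\[
\E\,\mathcal Q_\star(\phi_\star-m_\star)=\tfrac d2\,\E\,\mathcal Q_e(\phi_e-m_e)-\sum_{y\sim o}\E\big|\zeta_{y\to o}(m_\star-m_{\{o,y\}})\big|^2 .
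\]
By \eqref{e:info}, the last sum vanishes for almost every $s$. Fix such an $s$. Since $\Gamma_{y\to o}$ is not real, $\zeta_{y\to o}$ is injective on $\R^2$. So $m_\star$ agrees with $m_{\{o,y\}}$ on each edge $\{o,y\}$.

For almost every $V$, these posterior means are smooth functions of the observation, so the identity holds on all of $\mathcal V$. Since $d\ge3$, the values at $o$ and at any two of its neighbors are free coordinates on $\mathcal V$. Hence the $o$-coordinate of $m_\star$ is a function $F_o(\varphi_o)$ of $\varphi_o$ alone. By invariance, the same holds at every vertex. As $m_\star\in\mathcal V$, we get
\[
(V_o-E)F_o(f_o)=\sum_{y\sim o}F_y(f_y)\qquad\text{for all }f\in\mathcal V .
\]
Differentiating in the directions $\delta_y-\delta_{y'}$ shows that the $F_y$ are affine with a common slope. Since $V_o\ne E$, the function $F_o$ is affine with the same slope. The slope is thus an invariant function of the i.i.d.\ field $V$, and so it is a constant $\kappa$.

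Let $p$ be the density of $\varphi_o$ given $V$. Gaussian integration by parts gives $\sqrt s\,F_o(x)=x+Y_E(\log p)'(x)$. So $p$ is Gaussian with variance $Y_E/(1-\sqrt s\,\kappa)$. Dividing characteristic functions proves the claim.
\end{proof}

\section{Criteria for GOE and Poisson Statistics}\label{s:criteria}
This section proves Lemma~\ref{l:criteria}. We work with the simple graph and abbreviate $\fn=\fn(E)$.

\subsection{Delocalization}
Let $E\in\cD$. Number the eigenvalues so that $\dots\le e_0\le0<e_1\le\cdots$. Put $\phi_j=\sqrt Nu_j$, with independent uniform signs. Let $x_1,x_2,\dots$ be independent uniform vertices, and define $g_N(w)=(G_{x_ax_b}(E+w/N))_{a,b\ge1}$.

By Lemma~\ref{l:standard}, the following objects are jointly tight: the process $\Xi_N$; the numbers $e_j\in[-\infty,\infty]$; the local law of $(V_N,(\phi_j)_j)$; the lifts of these functions at $x_1,x_2,\dots$; and the functions $g_N$. Pass to a convergent subsequence, and realize the convergence almost surely. Along a further subsequence, the graphs are almost surely generic.

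Call the limits $\Xi$, $e_j$, $\Pi$, $(V^a,(\phi^a_j)_j)$, and $g$. The law $\Pi$ is invariant under automorphisms, because the orderings were uniform. Given $(\Xi,\Pi)$, the pairs $(V^a,\phi^a)$ are independent samples of $\Pi$. Let $\Theta_a$ be the boundary value $R_{oo}(E+\iu0)$ in the environment $V^a$, and let $Y_a=\Im\Theta_a$.

At fixed height, $G_{x_ax_a}$ converges to the tree resolvent. So Proposition~\ref{p:deloc} gives $g_{aa}(\iu L)\to\Theta_a$ in probability as $L\to\infty$. The Ward identity gives $\E|g_{ab}(\iu L)|^2\le C/L$ for $a\ne b$. In particular, the Herglotz representation of $g$ has no linear term, and
\begin{equation}\label{e:herglotz}
g_{ab}(w)-g_{ab}(\iu L)=\sum_j\phi_j^a(o)\phi_j^b(o)\Big(\frac1{e_j-w}-\frac1{e_j-\iu L}\Big).
\end{equation}

\smallskip\noindent\emph{Step 1: The eigenvectors.}
Adding $s/N$ to every potential translates all $e_j$ by $s$ and preserves the eigenvectors. It changes the law of $V_N$ by $O(|s|N^{-1/2})$ in total variation. Hence $\Xi$ and $\sum_j\phi_j^1(o)^2\delta_{e_j}$ are stationary. Since $Y_1>0$, the process $\Xi$ is almost surely nonempty. By stationarity, all $e_j$ are finite.

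Let $F\in\R^N$ be obtained by evaluating a bounded Lipschitz function of finitely many nearby potentials at each vertex. The measure $I\mapsto N^{-1}\E\sum_{e_j\in I}\langle u_j,F\rangle^2$ has bounded total mass. By the same shift, it is asymptotically translation invariant, so it tends to zero on bounded sets. It follows that $\E_\Pi[\phi_j(o)\mid V]=0$.

Apply Proposition~\ref{p:wave} to all finite rational combinations of the $\phi_j$. Under $\Pi$ and given $V$, the vector $(\phi_j(o))_j$ is centered Gaussian with covariance $c_{jl}Y_E/(\pi\fn)$, where $c_{jl}=\E_\Pi[\phi_j(o)\phi_l(o)]$. Orthonormality and Fatou's lemma give $(c_{jl})\le I$.

We show that no variance is lost. The measure $\sum_jc_{jj}\delta_{e_j}$ has intensity $\pi^{-1}\E\Im g_{11}(\iu L)$, for every $L$. By Fatou's lemma, this is at least $\pi^{-1}\E Y_1=\fn$. On the other hand, by Lemma~\ref{l:standard}(1), the intensity of $\Xi$ is at most
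\[
\liminf_{N\to\infty}\pi^{-1}\E\Im G_{x_1x_1}(E+\iu L/N)=\E\,\tilde\rho\big(V^1_o-1/g_{11}(\iu L)\big).
\]
As $L\to\infty$, the right side tends to $\E\tilde\rho(V_o^1-1/\Theta_1)$, which equals $\fn$ by \eqref{e:dos}. So $c_{jj}=1$ for all $j$, and therefore $(c_{jl})=I$.

Thus the variables $Z_j^a=\phi_j^a(o)\sqrt{\pi\fn/Y_a}$ are independent standard Gaussians, independent of $\Xi$ and of the environments $V^a$. This gives weak convergence of the empirical law of each $\phi_j$. Its second moment is preserved, so the $W_2$ statement in Theorem~\ref{t:main}(2) follows.

\smallskip\noindent\emph{Step 2: The scattering matrix.}
Restrict to indices $a\le k$. Let $\Theta$, $Y$, and $\mathsf V$ be the diagonal matrices with entries $\Theta_a$, $Y_a$, and $V_o^a$. Put $Z_j=(Z_j^a)_{a\le k}$ and $f(w)=Y^{-1/2}(g(w)-\Re\Theta)Y^{-1/2}$. By \eqref{e:herglotz}, in probability,
\begin{equation}\label{e:f}
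f(w)=\iu I+\lim_{L\to\infty}\frac1{\pi\fn}\sum_jZ_jZ_j^T\Big(\frac1{e_j-w}-\frac1{e_j-\iu L}\Big).
\end{equation}
Hence $\cS(w)=(f(w)-\iu)(f(w)+\iu)^{-1}$ is independent of the environments. Its law is invariant under $\cS\mapsto O\cS O^T$ for orthogonal $O$.

Fix $w\in\bH$. The matrix $g(w)$ is invertible, because $\Im g(w)>0$. The function $\Omega(w)=\mathsf V-g(w)^{-1}$ is a limit of self-energies shifted by $E$, so it is independent of $\mathsf V$. So is $\Sigma=\mathsf V-\Theta^{-1}=\lim_{L\to\infty}\Omega(\iu L)$, jointly with $\Omega$. We have
\[
g-\Theta=\Theta(\Omega-\Sigma)g,\qquad g-\bar\Theta=\bar\Theta(\Omega-\bar\Sigma)g,\qquad Y=|\Theta|^2\Im\Sigma .
\]
With $\vartheta=\arg\Theta$, these identities give
\[
\cS=e^{\iu\vartheta}\,(\Im\Sigma)^{-1/2}(\Omega-\Sigma)(\Omega-\bar\Sigma)^{-1}(\Im\Sigma)^{1/2}\,e^{\iu\vartheta}.
\]
Given $\Sigma$, the middle factor is independent of $\mathsf V$, while $\vartheta$ is a function of $\mathsf V$ with a positive density on $(0,\pi)^k$. But the law of $\cS$ given $(\Sigma,\mathsf V)$ does not depend on $(\Sigma,\mathsf V)$. So this law is invariant under $\cS\mapsto D\cS D$ for a set of diagonal unitaries $D$ of positive measure, and hence for all of them.

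Orthogonal matrices and diagonal unitaries generate $\mathrm U(k)$. So the law of $\cS(w)$ is invariant under $\cS\mapsto O\cS O^T$ for every unitary $O$. Almost surely no $e_j$ equals zero. Letting $w\to0$, the matrix $f(0)$ is real symmetric, and $\cS(0)$ is symmetric and unitary. By invariance, $\cS(0)$ belongs to the circular orthogonal ensemble.

\smallskip\noindent\emph{Step 3: The eigenvalues.}
Almost surely $\sum_je_j^{-2}<\infty$. So, given $\Xi$, the centered part of the sum in \eqref{e:f} converges in $L^2$. For each $M$ we obtain
\[
\pi\fn f(0)=\sum_{|e_j|\le M}\frac{Z_jZ_j^T}{e_j}+\sum_{|e_j|>M}\frac{Z_jZ_j^T-I}{e_j}+\alpha_MI,
\]
where the scalar $\alpha_M$ does not depend on $k$. Divide by $k$ and let $k\to\infty$. The nonzero eigenvalues of the first term converge to the numbers $1/e_j$ with $|e_j|\le M$, by the law of large numbers. The squared Hilbert--Schmidt norm of the second term has conditional mean at most $2\sum_{|e_j|>M}e_j^{-2}$. The third term vanishes. So, away from zero, the spectrum of $\pi\fn f(0)/k$ converges in probability to $\{1/e_j\}$.

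This spectrum also consists of the numbers $-\pi\fn k^{-1}\cot(\beta/2)$, where $\beta\in(-\pi,\pi]$ ranges over the eigenangles of $\cS(0)$. The points $k\beta/2\pi$ converge to the $\mathrm{Sine}_1$ process of unit intensity \cite[Chapter 7]{For10}, which is symmetric under reflection. Hence $\{\fn e_j\}$ has this law. Since the subsequence was arbitrary, Theorem~\ref{t:main}(2) follows.\qed

\subsection{Localization}
Let $E\notin\cD$. Take $f(e)=\sum_ic_i\Im(e-w_i)^{-1}$, a finite sum with $c_i>0$ and $w_i\in\bH$, and put $z_i=E+w_i/N$. Elementary symmetric functions of eigenvalues are sums of principal minors. So, with $S=\{1,\dots,k\}$,
\begin{equation}\label{e:fact}
\E\sum_{j_1,\dots,j_k\text{ distinct}}\ \prod_{r=1}^kf(e_{j_r})=\frac{N!}{(N-k)!\,N^k}\,\E\det\Big(\sum_ic_i\Im G_{SS}(z_i)\Big).
\end{equation}
Let $D_i$ be the diagonal part of $V_S-z_i-\Sigma_S(z_i)$, so that $-\Im D_i\ge\Im z_i$. Consider the event that, for each $i$, the off-diagonal part of $\Sigma_S(z_i)$ has norm at most $\eps\Im z_i$. This event does not depend on $V_S$, and its probability tends to one by Proposition~\ref{p:loc}. On it, the resolvent expansion gives, for all vectors $v$,
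\[
\big|\langle v,(G_{SS}(z_i)-D_i^{-1})v\rangle\big|\le2\eps\Im z_i\,\|D_i^{-1}v\|^2\le2\eps\,\langle v,\Im D_i^{-1}v\rangle .
\]
Thus the determinant in \eqref{e:fact} is $1+O(\eps)$ times a product of $k$ diagonal terms. The expectation of this product over $V_S$ is
\[
\prod_{x\in S}\sum_i\pi c_i\,\tilde\rho\big(z_i+\Sigma_S(z_i)_{xx}\big).
\]
By Proposition~\ref{p:loc} and exchangeability of the vertices, its mean tends to $(\pi\fn\sum_ic_i)^k$. On the complementary event, we use $f(e)\le C\Im(e-\iu)^{-1}$ and Lemma~\ref{l:standard}(3), which give a contribution $o(1)$. So \eqref{e:fact} tends to $(\fn\int f)^k$.

Since this holds for every $k$, all moments of $\Xi_N(f)$ are bounded. By Wegner's estimate, the points with $|e_j|>M$ contribute at most $C/M$ to its mean. Hence the $k$th factorial moment measure of any subsequential limit assigns the value $(\fn\int f)^k$ to $f^{\otimes k}$. By polarization, this measure has the same Poisson integral as $\fn^k$ times Lebesgue measure, so the two are equal. These moments characterize the Poisson process of intensity $\fn$.

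It remains to prove \eqref{e:loc}. An eigenvalue $\lambda$ whose eigenvector $u$ does not vanish at vertex $1$ satisfies $V_1=\lambda+\Sigma_1(\lambda)$ and $u(1)^{-2}=1+\Sigma_1'(\lambda)$, where the prime denotes the derivative. Change variables from $V_1$ to $\lambda$. By exchangeability, the expectation in \eqref{e:loc} is at most
\[
\|\rho\|_\infty\int_{-L}^L\P\big(1+\Sigma_1'(E+e/N)\ge\delta^{-1}\big)\,de .
\]
The function $\Sigma_1$ is the Stieltjes transform of a positive measure on the spectrum of the graph with vertex $1$ deleted. By Wegner's estimate, this spectrum stays at distance $\eps/N$ from $E+e/N$ with probability at least $1-C\eps$. In that case, $\Sigma_1'(E+e/N)\le C_{L,\eps}\,N\Im\Sigma_1(E+\iu/N)$. The right side is tight by Proposition~\ref{p:loc}. Letting $N\to\infty$, then $\delta\to0$, and then $\eps\to0$ proves \eqref{e:loc}.\qed

\begin{thebibliography}{DAKS14}\small
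\bibitem[AAT73]{AAT73} R. Abou-Chacra, P. W. Anderson, and D. J. Thouless. A selfconsistent theory of localization. \emph{J. Phys. C} 6 (1973).
\bibitem[AL25]{AL25} A. Aggarwal and P. Lopatto. Mobility edge for the Anderson model on the Bethe lattice. arXiv:2503.08949.
\bibitem[AM93]{AM93} M. Aizenman and S. Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. \emph{Comm. Math. Phys.} 157 (1993).
\bibitem[AW06]{AW06} M. Aizenman and S. Warzel. The canopy graph and level statistics for random operators on trees. \emph{Math. Phys. Anal. Geom.} 9 (2006).
\bibitem[AW13]{AW13} M. Aizenman and S. Warzel. Resonant delocalization for random Schr\"odinger operators on tree graphs. \emph{J. Eur. Math. Soc.} 15 (2013).
\bibitem[AS17]{AS17} N. Anantharaman and M. Sabri. Quantum ergodicity for the Anderson model on regular graphs. \emph{J. Math. Phys.} 58 (2017).
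\bibitem[And58]{And58} P. W. Anderson. Absence of diffusion in certain random lattices. \emph{Phys. Rev.} 109 (1958).
\bibitem[BS19]{BS19} \'A. Backhausz and B. Szegedy. On the almost eigenvectors of random regular graphs. \emph{Ann. Probab.} 47 (2019).
\bibitem[Bap14]{Bap14} V. Bapst. The large connectivity limit of the Anderson model on tree graphs. \emph{J. Math. Phys.} 55 (2014).
\bibitem[BHY19]{BHY19} R. Bauerschmidt, J. Huang, and H.-T. Yau. Local Kesten--McKay law for random regular graphs. \emph{Comm. Math. Phys.} 369 (2019).
\bibitem[BHS07]{BHS07} J. Bellissard, P. Hislop, and G. Stolz. Correlation estimates in the Anderson model. \emph{J. Stat. Phys.} 129 (2007).
\bibitem[BO01]{BO01} A. Borodin and G. Olshanski. Infinite random matrices and ergodic measures. \emph{Comm. Math. Phys.} 223 (2001).
\bibitem[Bro95]{Bro95} P. W. Brouwer. Generalized circular ensemble of scattering matrices for a chaotic cavity with nonideal leads. \emph{Phys. Rev. B} 51 (1995).
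\bibitem[Cha07]{Cha07} S. Chatterjee. Stein's method for concentration inequalities. \emph{Probab. Theory Related Fields} 138 (2007).
\bibitem[DAKS14]{DAKS14} A. De Luca, B. L. Altshuler, V. E. Kravtsov, and A. Scardicchio. Anderson localization on the Bethe lattice: nonergodicity of extended states. \emph{Phys. Rev. Lett.} 113 (2014).
\bibitem[DM26]{DM26} A. Dembo and T. McKenzie. The Gaussian wave for graphs of finite cone type. arXiv:2603.04386.
\bibitem[DS25]{DS25} R. Drogin and C. K. Smart. The regular tree Anderson model at low disorder. arXiv:2511.10564.
\bibitem[For10]{For10} P. J. Forrester. \emph{Log-Gases and Random Matrices}. Princeton University Press, 2010.
\bibitem[FHS07]{FHS07} R. Froese, D. Hasler, and W. Spitzer. Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem. \emph{Comm. Math. Phys.} 269 (2007).
\bibitem[Gei15]{Gei15} L. Geisinger. Poisson eigenvalue statistics for random Schr\"odinger operators on regular graphs. \emph{Ann. Henri Poincar\'e} 16 (2015).
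\bibitem[GV07]{GV07} G. M. Graf and A. Vaghi. A remark on the estimate of a determinant by Minami. \emph{Lett. Math. Phys.} 79 (2007).
\bibitem[GSV05]{GSV05} D. Guo, S. Shamai, and S. Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory} 51 (2005).
\bibitem[HHW26]{HHW26} Y. He, J. Huang, and X. Wang. Bulk universality of random regular graphs. arXiv:2610.08127.
\bibitem[Kle98]{Kle98} A. Klein. Extended states in the Anderson model on the Bethe lattice. \emph{Adv. Math.} 133 (1998).
\bibitem[KS80]{KS80} H. Kunz and B. Souillard. Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires. \emph{Comm. Math. Phys.} 78 (1980).
\bibitem[LL26]{LL26} S. Liu and P. Lopatto. Mobility edge for the Anderson model on random regular graphs. arXiv:2603.14230.
\bibitem[Min96]{Min96} N. Minami. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. \emph{Comm. Math. Phys.} 177 (1996).
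\bibitem[OAI26a]{OAI26a} OpenAI. GOE bulk universality for fixed-degree random regular graphs. Preprint, September 2026, github.com/openai/math.
\bibitem[OAI26b]{OAI26b} OpenAI. Fixed-energy universality for weak Anderson disorder on random regular graphs. Preprint, October 2026, github.com/openai/math.
\bibitem[Sch74]{Sch74} H. H. Schaefer. \emph{Banach Lattices and Positive Operators}. Springer, 1974.
\bibitem[TM19]{TM19} K. S. Tikhonov and A. D. Mirlin. Statistics of eigenstates near the localization transition on random regular graphs. \emph{Phys. Rev. B} 99 (2019).
\bibitem[TMS16]{TMS16} K. S. Tikhonov, A. D. Mirlin, and M. A. Skvortsov. Anderson localization and ergodicity on random regular graphs. \emph{Phys. Rev. B} 94 (2016).
\bibitem[Wor99]{Wor99} N. C. Wormald. Models of random regular graphs. \emph{Surveys in Combinatorics}, Cambridge University Press, 1999.
\end{thebibliography}

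\end{document}
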